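\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kD}{\mathcal{D}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Leb}{Leb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}

\title[A universal localization threshold for VRRW]{A universal localization threshold for vertex-reinforced random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

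\begin{document}

\begin{abstract}
We study the vertex reinforced random walk (VRRW) with a nonlinear weight $w$ on an arbitrary infinite connected graph of bounded degree. For non-decreasing weights of regular growth, the walk localizes with positive probability if and only if $w(n)\ge n\exp(-(\log n)^\beta)$ for some $\beta<1$ and all large $n$. The threshold is thus the same on all these graphs. When the inequality holds for some $\beta<1/2$, in particular when $w$ grows at least linearly, localization is almost sure.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simple graph of bounded degree and let $w:\N\to(0,\infty)$ be a weight sequence. The \emph{vertex reinforced random walk} (VRRW), which goes back to Pemantle \cite{P}, starts from a vertex $o$ and moves according to
$$\pp\{X_{n+1}=y\mid\kF_n\}=\frac{w(Z_n(y))}{\sum_{z\sim X_n}w(Z_n(z))},\qquad y\sim X_n.$$
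Here $Z_n(y):=\sum_{k=0}^n1_{\{X_k=y\}}$ and $(\kF_n)$ is the natural filtration. The walk \emph{localizes} if its range is finite. The basic problem is to find the weights for which this happens.

\medskip

On $\Z$, a great deal is known. With a linear weight, the range is finite \cite{PV} and exactly five sites are visited infinitely often \cite{T}. With a weight of order $n^\alpha$, $\alpha<1$, the range is infinite \cite{V2}. Basdevant, Schapira and Singh found a transition between traps of five and of four sites at $n\log\log n$ \cite{BSS}, and Schapira \cite{Sch} gave conditions for localization on five sites. In \cite{BSS2}, localization is characterized for a class of sublinear weights by the boundedness of some iterate of a nonlinear integral operator, and a simpler test is asked for. These results on localization use the order structure of the line, notably through monotone couplings.

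\medskip

On general graphs, two kinds of weights have been treated. If $\sum1/w(n)<\infty$, the walk localizes almost surely, as shown by Bena\"im, Raimond and Schapira \cite{BRS} (see also Cotar and Thacker \cite{CT}). If $w$ is linear, it localizes with positive probability, by results of Volkov \cite{V1} and of Bena\"im and Tarr\`es \cite{BT}. Volkov proved that this probability is $1$ on trees of bounded degree, and conjectured the same for all graphs of bounded degree. To our knowledge, the nonlinear weights such that
\begin{equation}\label{nonsum}
\sum_{n\ge0}\frac1{w(n)}=\infty,
\end{equation}
which are those of \cite{BSS,BSS2,Sch}, have not been shown to produce localization even on $\Z^2$.

\medskip

This paper deals with these weights on every graph of bounded degree. Call $w$ \emph{regular} if it is non-decreasing and agrees, at all large integers, with a function from a Hardy field (a field of germs at $+\infty$ closed under differentiation). Any non-decreasing weight given by a formula made of arithmetic operations, $\exp$ and $\log$ is regular. Set
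$$\beta(w):=\inf\big\{\beta>0\ :\ w(n)\ge n\,e^{-(\log n)^\beta}\text{ for all large }n\big\}\in[0,1].$$

\begin{theo}\label{main}
Let $G$ be an infinite connected graph of bounded degree, and let $w$ be a regular weight satisfying \eqref{nonsum}. Then
\begin{eqnarray*}
\beta(w)<1&\Longleftrightarrow&\text{the VRRW localizes with positive probability,}\\
\beta(w)<1/2&\Longrightarrow&\text{the VRRW localizes almost surely.}
\end{eqnarray*}
\end{theo}

So the possibility of localization depends only on the weight, and not on the dimension or any other feature of the graph. For instance, $n\exp(-(\log n)^{0.99})$ can trap the walk on every such graph, while $n\exp(-\log n/\log\log n)$ traps it on none. For $G=\Z$ and regular weights, this is a test of the kind asked for in \cite{BSS2}. Together with the result of \cite{BRS} quoted above, the second assertion gives the following.

\begin{cor}
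If $w$ is regular and $\liminf w(n)/n>0$, then the VRRW localizes almost surely on every graph of bounded degree.
\end{cor}

This covers the whole scale between linear and reciprocally summable weights, including the weight $n\log\log n$ of \cite{BSS}. Volkov's conjecture is the case $w(n)=n+1$. We expect localization to be almost sure also when $1/2\le\beta(w)<1$, but we do not prove it.

\medskip

The main difficulty with almost sure localization is that a walk with infinite range might always stay close to heavily visited sites, which would spoil every new trap. We show that such sites are rare, using two tools. The first is time reversal. It bounds the probability of a local time configuration by a Lebesgue volume, an estimate of the type found by Cotar and Limic \cite{CL} and by Cotar and Thacker \cite{CT}. It also gives a forward--backward martingale decomposition, in the spirit of Lyons and Zheng \cite{LZ}. From it we deduce that the local times follow a differential equation, provided that each site is read on its own clock. No mixing estimate is needed. The second tool is an indefinite quadratic form which is monotone along this equation, as in Wojtkowski's work on Lyapunov exponents \cite{Wo}. It shows that the reachable configurations with many heavily visited sites have a very small volume. Finally, we prove that solutions of the equation cannot travel through the graph. This uses a variant of the Lyapunov function of \cite{P,BT} and {\L}ojasiewicz's length argument \cite{L}. For nonlinear weights, a second Lyapunov function is needed to control the slow motion along the equilibria.

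\medskip

Section \ref{sec2} is deterministic and studies the differential equation. Section \ref{sec3} relates it to the walk. Theorem \ref{main} is proved in Section \ref{sec4}. The appendix contains the facts about regular weights and an inequality of {\L}ojasiewicz type.

\section{Orbits}\label{sec2}

\subsection{The weight function and associated quantities}
Throughout, $w$ is regular, satisfies \eqref{nonsum}, and is normalized by $w(0)=1$. We set
$$W(n):=\sum_{k<n}\frac1{w(k)}.$$
All graphs have degrees at most $D$, and $A$ denotes the adjacency matrix. In Sections \ref{sec2} and \ref{sec3} we assume that $\beta(w)<1$. We fix $\beta\in(\beta(w),1)$ and put $\theta:=1-\beta$. Unless otherwise stated, the positive constants $c,C$ and the meaning of ``large'' depend only on $w$, $\beta$ and $D$. The next lemma is proved in the appendix.

\begin{lem}\label{weights}
The weight $w$ is regularly varying with index $1$, we have $w(n+1)/w(n)=1+O(1/n)$, and $\log W(n)\le(\log w(n))^\beta$ for large $n$. There is a smooth increasing bijection $U$ of $\R$, affine near $-\infty$, such that the functions
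$$b:=U',\qquad\eps:=b'/b,\qquad\beps(\tau):=\max(|\eps(\tau)|,\tau^{-3/2})$$
have the following properties.
\begin{enumerate}
\item[(a)] $|U(\log w(n))-W(n)|\le C/w(n)$ for all $n$, and $b(\log w(n))\sim n/w(n)$.
\item[(b)] $|\eps|\le1/10$ on $\R$.
\item[(c)] $\beps$ is regularly varying with negative index. As $\tau\to\infty$, $\beps=O(\tau^{-\theta})$, $\eps'=O(\beps/\tau)$ and $\eps''=O(\beps/\tau^2)$.
\item[(d)] Either $\beps=\tau^{-3/2}$ for all large $\tau$, or $\beps=|\eps|$ for all large $\tau$.
\end{enumerate}
\end{lem}

For a linear weight one can take $b$ constant. In general, define
$$\phi_\tau(z):=\frac{b(\tau+\log z)}{b(\tau)},\qquad a_\tau(z):=\frac z{\phi_\tau(z)},\qquad\ell(\tau):=\int_\tau^\infty b(s)e^{-s}\,ds,$$
with $\phi_\tau$ extended to $z=0$ by continuity. The lemma gives, for $s\geq0$,
\begin{equation}\label{basic}
|\log\phi_\tau(z)|\le\tfrac1{10}|\log z|,\qquad\ell(\tau)\asymp b(\tau)e^{-\tau},\qquad\ell(\tau+s)\le e^{-s/2}\ell(\tau).
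\end{equation}
It also gives $|\log b(\tau)|\le C\tau^\beta$ for $\tau\ge1$. We will often use the following consequence: if $\tau$ is large and $\sigma$ is of order $\tau$, an error of size $e^{-c\tau}$ is much smaller than $|U(\sigma\pm1)-U(\sigma)|$.

\subsection{Definition of orbits}
The local times will approximately solve the system $\frac d{dt}W(z_x)=-\sum_{y\sim x}w(z_y)$, where $t$ is the time left before blow-up. We describe approximate solutions in the variables $t=\ell(\tau)$ and $v_x=e^{-\tau}w(z_x)$. Below, $K\ge1$ is a constant whose value is given by Lemma \ref{pathorbit}.

\begin{defin}
Let $H$ be a finite graph, $u\in\R^H$ and $\xi\in[1,\infty)^H$. An \emph{orbit} with \emph{endpoint} $u$ and \emph{defect} $\xi$ is a measurable map $v:\R_+\to[0,K]^H$, with $v_x(\tau)\notin(0,e^{-\tau})$, such that
$$T(\tau):=\int_\tau^\infty b(s)v(s)\,ds\qquad\text{and}\qquad h(\tau):=u-AT(\tau)$$
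are finite and satisfy, for all $x\in H$ and $\tau,\sigma\ge0$,
\begin{equation}\label{orbit}
\begin{aligned}
v_x(\tau)\le e^{\sigma-\tau}&\ \Longrightarrow\ h_x(\tau)\le U(\sigma)+\xi_xe^{-\sigma/3},\\
v_x(\tau)\ge e^{\sigma-\tau}&\ \Longrightarrow\ h_x(\tau)\ge U(\sigma)-\xi_xe^{-\sigma/3}.
\end{aligned}
\end{equation}
\end{defin}

The \emph{smoothed orbit} is $\tilde v_x(\tau):=\exp(U^{-1}(h_x(\tau))-\tau)$. Since $\dot h=bAv$, we have almost everywhere
\begin{equation}\label{smooth}
\dot{\tilde v}_x=a_\tau(\tilde v_x)(Av)_x-\tilde v_x.
\end{equation}

\begin{lem}\label{elem}
Let $\tau$ be large.
\begin{enumerate}
\item[(a)] If $\xi_x\le e^{\tau/12}$, then $|v_x(\tau)-\tilde v_x(\tau)|\le C\xi_xe^{-\tau/12}$.
\item[(b)] Two orbits $v,v'$ on $H$ satisfy $(v'_x-v_x)(h'_x-h_x)\ge-K(\xi_x+\xi'_x)e^{-\tau/3}$ at time $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta:=\xi_xe^{-\tau/12}\le1$. For $\sigma\in[\tau/2,2\tau]$ we have $\xi_xe^{-\sigma/3}\le\eta e^{-\tau/12}$, so the bounds in \eqref{orbit} may be replaced by $U(\sigma\pm\eta)$. The choice $e^{\sigma-\tau}=v_x+\eta$ gives $\tilde v_x\le(v_x+\eta)e^\eta$. If $v_x\ge\eta$, the choice $e^{\sigma-\tau}=v_x$ gives $\tilde v_x\ge v_xe^{-\eta}$. This proves (a). For (b), suppose that $v'_x>v_x$ and apply \eqref{orbit} to both orbits with $e^{\sigma-\tau}=v'_x$. We get $h'_x-h_x\ge-(\xi_x+\xi'_x)(e^\tau v'_x)^{-1/3}$, and we multiply by $v'_x-v_x\le v'_x\le K$.
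\end{proof}

\subsection{The volume of the set of endpoints}
The next result says that few points are the endpoint of an orbit which carries a large mass for a long time.

\begin{prop}\label{volume}
There is $\kappa\in(0,1]$ with the following property. Let $H$ have $m$ vertices, let $\tau$ be large, let $\kA\ge0$, and let $Q,Q'$ be unit cubes of $\R^H$. Let $\Omega\subset Q$ be a Borel set, each point of which is the endpoint of an orbit such that
$$|\xi|_1\le me^{\tau/24},\qquad T(\tau)\in Q',\qquad\int_\tau^{(1+\kappa)\tau}|v(s)|_1\,ds\ge\kA.$$
Then $\Leb(\Omega)\le C^me^{-c\kA}$.
\end{prop}

\begin{proof}
Put $\tau':=(1+\kappa)\tau$, $\rho:=e^{-\tau/100}$, $\eta:=\rho^{3/2}$ and $\Gamma:=\rho^{-1/20}$. Then $b^{\pm1}\le\Gamma$ on $[\tau,\tau']$, and the orbits under consideration satisfy
\begin{equation}\label{fewbad}
|\xi|_1e^{-\tau/12}\le m\rho^4.
\end{equation}
Recall that a Euclidean ball of radius $\sqrt m$ in dimension at most $m$ has volume at most $C^m$. Let $P$ be the span of the eigenvectors of $A$ with negative eigenvalue, $d$ its dimension, and $\pi$ the orthogonal projection on $P$. For $Y\in\R^H$, set
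$$q(Y):=-\langle Y,AY\rangle,\qquad\|Y\|^2:=\langle Y,\sqrt{A^2}\,Y\rangle.$$
The form $q$ has positive index $d$. We have $q(Y)=2\|\pi Y\|^2-\|Y\|^2$, $\|Y\|\le\sqrt D|Y|_2$ and $|AY|_2\le\sqrt D\|Y\|$.

\smallskip
\emph{Step 1: slices.} By Fubini's theorem, it is enough to bound the $d$-dimensional volume of $\Omega\cap(u^0+P)$ for $u^0\in\Omega$. The points of this slice can be written $u^0-Ap$ with $p\in\kE:=\{p\in P:|Ap|_2\le\sqrt m\}$. Let $\kP$ be a maximal family of such vectors $p$ at mutual $\|\cdot\|$-distance at least $2\eta\sqrt m$. The slice has volume at most $C^m\eta^d|\kP|$, so we must show that
\begin{equation}\label{goal}
|\kP|\le C^m\eta^{-d}e^{-c\kA}.
\end{equation}
For each $p\in\kP$, choose an orbit as in the statement and set $Y(s):=p+T(s)$. Then $h=u^0-AY$ and $\dot Y=-bv$. For two members of $\kP$, the derivative of $q(Y'-Y)$ is $-2b\langle v'-v,h'-h\rangle$. Integrating from $s$ to $\infty$ and using Lemma \ref{elem}(b), we get
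\begin{equation}\label{cone}
q(Y'(s)-Y(s))\ge\|p'-p\|^2-m\rho^4\ge m\eta^2\qquad\text{for all }s\ge\tau.
\end{equation}

\smallskip
\emph{Step 2: classes.} The points $\pi Y(\tau)$ lie in a translate of $(D+1)\kE$. The ball $\{p\in P:\|p\|\le\sqrt m\}$ is contained in $\sqrt D\,\kE$, and its volume is that of $\kE$ multiplied by $\prod_{\lambda<0}|\lambda|^{1/2}$, where $\lambda$ runs over the eigenvalues of $A$. This product is at least $D^{-m/2}$, because the product of all nonzero eigenvalues is a nonzero integer and each $|\lambda|\le D$. Hence $C^m\rho^{-d}$ balls of $\|\cdot\|$-radius $\rho\sqrt m$ cover the points $\pi Y(\tau)$.

If two of them lie in the same ball, then $\|Y'(\tau)-Y(\tau)\|\le3\rho\sqrt m$ by \eqref{cone}. The corresponding points $AY(\tau)$ thus lie in a Euclidean ball of radius $C\rho\sqrt m$, which is covered by $C^m$ cubes of side $\rho$. So $\kP$ splits into at most $C^m\rho^{-d}$ classes, within each of which
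\begin{equation}\label{class}
\|Y'(\tau)-Y(\tau)\|\le3\rho\sqrt m,\qquad|AY'(\tau)-AY(\tau)|_\infty\le\rho.
\end{equation}

\smallskip
\emph{Step 3: linearization.} Fix a class and a reference orbit $v$ in it. For $s\in[\tau,\tau']$, put $a_x(s):=a_s(\tilde v_x(s))$ if $\xi_x\le e^{\tau/12}$, and $a_x(s):=0$ otherwise. Then $0\le a_x\le C$. Let $J$ solve $\dot J=\diag(a)AJ$ with $J(\tau)=I$. If $\kappa$ is small, Gronwall's lemma gives, on $[\tau,\tau']$ and for all vectors $Y$,
$$\Gamma^{-1}\|Y\|\le\|JY\|\le\Gamma\|Y\|,\qquad|AJY|_\infty\le\Gamma|AY|_\infty.$$
For an orbit $v'$ of the class, set $\Delta:=Y'-Y$, $y:=-AJ\Delta(\tau)$ and $r:=\Delta-J\Delta(\tau)$. Then $|y|_\infty\le\Gamma\rho\le b$, and
$$h'-h=y-Ar,\qquad\dot r_x=-b(v'_x-v_x)+a_xy_x.$$
Now $b\tilde v_x=F(h_x)$, where $F(z):=b(s)\exp(U^{-1}(z)-s)$. By \eqref{basic}, we have $0\le F'\le C$ and $|F''|\le C/b(s)$ on $\{z\le U(s+C)\}$. If $\xi_x,\xi'_x\le e^{\tau/12}$, then $F'(h_x)=a_x$, so Lemma \ref{elem}(a) and Taylor's formula yield
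$$|\dot r_x|\le C\Big(|(Ar)_x|+y_x^2/b+b\min\big(1,(\xi_x+\xi'_x)e^{-\tau/12}\big)\Big).$$
For the other sites this holds trivially. By \eqref{fewbad}, we get $|\dot r|_2\le C(|r|_2+\Gamma^3\rho^2\sqrt m)$. Decreasing $\kappa$ if needed, we obtain $|r(\tau')|_2\le\Gamma^4\rho^2\sqrt m$, and therefore
\begin{equation}\label{linerr}
\|J(\tau')^{-1}r(\tau')\|\le\sqrt D\,\rho^{7/4}\sqrt m\le\eta\sqrt m/4.
\end{equation}

\smallskip
\emph{Step 4: size of a class.} The matrix $J(\tau')$ is the identity on $\ker A$. So $q_1(Y):=q(J(\tau')Y)$ is a form of positive index $d$ on the Euclidean space $(\R^H/\ker A,\|\cdot\|)$. Diagonalize it in an orthonormal basis $(e_i)$, with positive eigenvalues $\mu_1,\dots,\mu_d$, and put $\|Y\|_*^2:=\sum_{i\le d}\mu_iY_i^2\ge q_1(Y)$. Since $q(J(s)Y)$ is non-increasing in $s$, we have $\mu_i\le1$. Since $q_1\ge\Gamma^{-2}\|\cdot\|^2$ on $J(\tau')^{-1}P$, we have $\mu_i\ge\Gamma^{-2}$.

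By \eqref{cone} at time $\tau'$ and \eqref{linerr}, the points $Y'(\tau)$ of the class are at mutual $\|\cdot\|_*$-distance at least $\eta\sqrt m/2$. In the coordinates $(\sqrt{\mu_i}\,Y_i)_{i\le d}$ they lie, by \eqref{class}, in an ellipsoid with semi-axes $3\rho\sqrt{m\mu_i}\ge\eta\sqrt m$. Comparing volumes, the class has at most
$$C^m(\rho/\eta)^d\prod_{i\le d}\sqrt{\mu_i}$$
elements. Thus \eqref{goal} follows if we show that $\prod_{i\le d}\mu_i\le C^me^{-c\kA}$.

\smallskip
\emph{Step 5: a determinant.} Let $V(s)$ be the matrix with columns $J(s)e_1,\dots,J(s)e_d$, and let $\Sigma:=-V^TAV$. Then $\dot\Sigma=-2V^TA\diag(a)AV\le0$, $\Sigma(\tau')=\diag(\mu_i)$ and $\Sigma(\tau)\le I$. In particular $\Sigma$ is positive definite on $[\tau,\tau']$, and
$$\frac d{ds}\log\det\Sigma=-2\sum_xa_xM_{xx},\qquad M:=AV\Sigma^{-1}V^TA\ge0.$$
We also have $M+A\ge0$. Indeed, for any $Y$, the vector $Y^\perp:=Y+V\Sigma^{-1}V^TAY$ is $q$-orthogonal to the range of $V$, which is a maximal positive subspace for $q$. Hence $\langle Y,(M+A)Y\rangle=-q(Y^\perp)\ge0$.

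The matrices $M$ and $M+A$ have the same diagonal. So, for $x\sim y$, both $|M_{xy}|$ and $|M_{xy}+1|$ are at most $\sqrt{M_{xx}M_{yy}}$. This forces $M_{xx}M_{yy}\ge1/4$, hence $a_xM_{xx}+a_yM_{yy}\ge\sqrt{a_xa_y}$. Summing over edges,
\begin{equation}\label{det}
\prod_{i\le d}\mu_i\le\exp\Big(-\frac2D\int_\tau^{\tau'}\sum_{\{x,y\}:x\sim y}\sqrt{a_xa_y}\Big).
\end{equation}
Finally, \eqref{smooth} gives $\int_\tau^{\tau'}\tilde v_x\le C+\int_\tau^{\tau'}a_x(Av)_x$ whenever $\xi_x\le e^{\tau/12}$. By \eqref{basic} and Lemma \ref{elem}(a), we have $v_y\le C\sqrt{a_y}+C\xi_ye^{-\tau/12}$ for every $y$. Summing over $x$ and using \eqref{fewbad}, we find that the integral in \eqref{det} is at least $c\kA-Cm$.
\end{proof}

\subsection{Confinement}
In this subsection the graph may be infinite. A \emph{pseudo-solution} is a locally Lipschitz map $v$ from a half-line $[\tau_0,\infty)$ to $\ell^1$, with coordinates in $[0,2K]$, such that $v(\tau)$ has at most $\tau^2$ nonzero coordinates and, for almost every $\tau$,
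\begin{equation}\label{pseudo}
\sum_x\big|\dot v_x-a_\tau(v_x)(Av)_x+v_x\big|\le e^{-\tau/20}.
\end{equation}

\begin{prop}\label{confine}
Every pseudo-solution is bounded in $\ell^1$. Moreover, for every $B$ there are $r,\tau_1,c>0$, depending only on $B,w,\beta,D$, with the following property. If $\tau_0\ge\tau_1$ and $|v(\tau_0)|_1\le B$, then $v_x(\tau)\le e^{-c\tau}$ for all $\tau\ge\tau_0$ and all $x$ at distance at least $r$ from the support of $v(\tau_0)$.
\end{prop}

\begin{proof}
We may assume that $\tau_0$ is large. For $z\in[\tau^{-10},2K]$ and $l=\log z$, Lemma \ref{weights}(c) gives
\begin{equation}\label{taylor}
\phi_\tau(z)=1+\eps l+O(l^2\beps\tau^{-\theta}),\qquad\partial_\tau\phi_\tau(z)=\eps'l+O(l^2\beps\tau^{-1-\theta}).
\end{equation}
By \eqref{basic} and the bound on the support, the values $z<\tau^{-10}$ contribute $O(\tau^{-7})$ to each of the sums and integrals below. Define
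\begin{gather*}
E:=\sum_x\int_0^{v_x}\phi_\tau(z)\,dz-\frac12\langle v,Av\rangle,\qquad\Pi:=\sum_x\int_0^{v_x}\partial_\tau\phi_\tau(z)\,dz,\\
\kD:=\sum_xa_\tau(v_x)\big((Av)_x-\phi_\tau(v_x)\big)^2.
\end{gather*}
Let $E_0$ and $\kD_0$ be the same as $E$ and $\kD$ with $\phi_\tau$ replaced by $1$. Since $\phi_\tau^{\pm1}\le e^{o(\tau)}$ on $[0,2K]$, \eqref{pseudo} gives
\begin{equation}\label{energy}
\dot E=-\kD+\Pi+O(e^{-\tau/30}).
\end{equation}

\smallskip
\emph{Step 1: boundedness.} By \eqref{taylor},
$$\dot E\le\tau^{-1-\theta/2}(1+|v|_1),\qquad\frac d{d\tau}|v|_1=|v|_1-2E+o(1+|v|_1).$$
So $g:=|v|_1-4E-1$ satisfies $\dot g\ge g/2$. As $g=O(\tau^2)$, it must be non-positive. Thus $1+|v|_1\le4E+2$, and Gronwall's lemma yields $\sup|v|_1\le C(1+|v(\tau_0)|_1)$. From now on, constants may depend on $B$.

\smallskip
\emph{Step 2: fast motion.} The set $S:=\{x:(Av)_x>1/2\}$ has bounded cardinality, and
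\begin{equation}\label{offS}
\sum_{x\notin S}v_x\le C\kD+\tau^{-8}.
\end{equation}
Treating $S$ and its complement separately, we deduce from \eqref{taylor} that
$$\kD_0\le C(\kD+\beps^2),\qquad|E-E_0|\le C\beps+o(1)\kD,\qquad|\Pi|\le C\beps/\tau+o(1)\kD.$$
By Lemma \ref{loj}, there is a finite set $\kC$, depending only on $B,w,\beta,D$, such that
\begin{equation}\label{lojuse}
\dist(E_0,\kC)\le C(\kD+\beps^2)^{2/3}.
\end{equation}
Let $\tilde E:=E+C_1\int_\tau^\infty\beps(s)\,ds/s=E+O(\beps)$, and let $\tilde\kD$ be minus its derivative. If $C_1$ is large, then $\tilde\kD\ge\kD/2+\beps/\tau$. Since $\kD$ is bounded, it follows that
$$|\dot v|_1\le C\sqrt\kD+e^{-\tau/20}\le C\tilde\kD^{1/2},\qquad\dist(\tilde E,\kC)\le C(\tilde\kD^{3/5}+\beps).$$
Call a time \emph{fast} if $\beps\le\tilde\kD^{3/5}$, and \emph{slow} otherwise. At fast times, $|\dot v|_1\le C\tilde\kD\,\dist(\tilde E,\kC)^{-5/6}$. The function $\tilde E$ is bounded and decreasing, and $\dist(\cdot,\kC)^{-5/6}$ is locally integrable. Therefore
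\begin{equation}\label{fast}
\int_{\text{fast}}|\dot v|_1\le C.
\end{equation}
If $\beps=\tau^{-3/2}$, all times are fast. In Steps 3 and 4 we may thus assume that $\beps=|\eps|$.

\smallskip
\emph{Step 3: slow motion.} At a slow time there is $E_*\in\kC$ such that $\Psi:=(E-E_*)/|\eps|$ satisfies $|\Psi|<C_2$. Fix $E_*$ and consider any time when $|\Psi|<C_2$. Then $E_*$ is the point of $\kC$ closest to $E_0$. The leading terms of \eqref{taylor} cancel in $\Pi-(\eps'/\eps)(E-E_0)$, which is therefore $O(|\eps|\tau^{-1-\theta/2})$. By \eqref{energy} and \eqref{lojuse},
\begin{align*}
|\eps|\dot\Psi&\le-\kD+\frac C\tau(\kD+\eps^2)^{2/3}+C|\eps|\tau^{-1-\theta/2}\\
&\le-\frac\kD2+\frac C{\tau^3}+C|\eps|\tau^{-1-\theta/3}.
\end{align*}
As $|\eps|\ge\tau^{-3/2}$, the last two terms are integrable after division by $|\eps|$. We integrate the derivative of $\Psi$ truncated at $\pm C_2$, and sum over $E_*$. This gives
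\begin{equation}\label{slow}
\int_{\text{slow}}\frac\kD{|\eps|}\le C.
\end{equation}

\smallskip
\emph{Step 4: the rest points of the slow motion are isolated.} We claim that there is $\rho\in(0,\frac1{4D}]$ such that, for large $\tau$,
\begin{equation}\label{rigid}
v_x\in[\rho,2\rho]\text{ for some }x\quad\Longrightarrow\quad\kD\ge c\,\eps^2.
\end{equation}
Consider a sequence of times tending to infinity, and of values $v$ of pseudo-solutions obeying our bounds (possibly on different graphs), along which $\kD=o(\eps^2)$. Passing to a subsequence, the graph induced on $S$ is fixed, and the restriction of $v$ to $S$ converges to some $v^*$. Let $I$ be the support of $v^*$ and let $I':=\{x\in S:(Av^*)_x=1\}$. Since $\kD_0=O(\eps^2)$, we have $I\subset I'$ and, using \eqref{offS}, $\sum_{x\notin I'}v_x=O(\eps^2)$. For $x\in I$,
$$(Av)_x=\phi_\tau(v_x)+o(\eps)=1+\eps\log v^*_x+o(\eps).$$
Let $k\in\R^I$ be such that $Ak=0$ on $I'$. Then $\sum k_x=\langle Ak,v^*\rangle=0$ and $\langle Ak,v\rangle=O(\eps^2)$, so that $\sum_{x\in I}k_x\log v_x^*=0$.

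Suppose that $v^{**}$ is another such limit with the same $(S,I,I')$. Taking $k=v^*-v^{**}$ gives $\sum_{x\in I}(v_x^*-v_x^{**})(\log v_x^*-\log v_x^{**})=0$, whence $v^*=v^{**}$. There are finitely many triples $(S,I,I')$ up to isomorphism, so the nonzero coordinates of all possible limits form a finite set. Any $\rho\le\frac1{4D}$ such that $2\rho$ lies below this set satisfies \eqref{rigid}.

\smallskip
\emph{Step 5: conclusion.} If all times are fast, put $\rho:=\frac1{4D}$. In both cases, \eqref{fast}, \eqref{slow} and \eqref{rigid} show that the integral of $|\dot v|_1$, over the times when some coordinate is in $[\rho,2\rho]$, is at most $C$. Let $F_0$ be the support of $v(\tau_0)$, and let $F$ be the set of sites whose coordinate ever reaches $2\rho$. Then $|F\setminus F_0|\le C$. Besides, $\dot v_x<0$ when $v_x\ge\rho$ and $(Av)_x\le1/2$. So each site of $F\setminus F_0$ has a neighbour whose coordinate was at least $2\rho$ at an earlier time. Hence $F$ lies within bounded distance of $F_0$. Sites further away satisfy $(Av)_x\le1/2$ at all times.

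Suppose now that $x\notin F_0$ and that $(Av)_x\le\exp(-c\tau^\gamma)$ for all $\tau\ge\tau_0$, with $\gamma\in[0,1)$. Let $\gamma':=\min(\gamma+\theta,1)$ and $\psi(\tau):=\exp(-c'\tau^{\gamma'})$, with $c'$ small. When $\psi\le v_x\le2\psi$, we have $\log\phi_\tau(v_x)\ge-Cc'\tau^{\gamma'-\theta}\ge-c\tau^\gamma/2$, and therefore
$$\dot v_x\le-(1-e^{-c/2})v_x+e^{-\tau/20}<\dot\psi.$$
As $v_x(\tau_0)=0$, this shows that $v_x\le\psi$ at all times. We start from $\gamma=0$ and $c=\log2$, and apply this $\lceil1/\theta\rceil$ times, moving each time one step further from $F_0$.
\end{proof}

\section{Vertex reinforced random walk}\label{sec3}

In this section the walk lives on a connected graph, finite or not, with at least two vertices. We write $R_n:=\{X_0,\dots,X_n\}$ and
$$\omega_n(x):=w(Z_n(x)),\qquad N_n(x):=\sum_{y\sim x}\omega_n(y),\qquad\Theta_n(x):=\sum_{k<n}\frac{1_{\{X_k=x\}}}{N_k(x)}.$$
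Since $Z_n(x)\le1+\sum_{y\sim x}Z_n(y)$ and $w$ is regularly varying,
\begin{equation}\label{omegaN}
\omega_n(x)\le CN_n(x).
\end{equation}
The size of the configuration at time $n$ will be measured by
$$\nu_n:=\sum_{x\in R_n}\log\big(2+W(Z_n(x))\big)+\log N_n(X_n).$$
Note that $\nu_n\ge|R_n|$ and that $\nu_n\to\infty$.

\subsection{Time reversal}
A \emph{state} is a possible value $(x,Z)$ of $(X_n,Z_n)$. It determines $n$, $R_n$, $\omega_n$, $N_n$ and $\nu_n$. The \emph{backward chain} jumps from $(x,Z)$ to $(y,Z-1_x)$, for $y\sim x$, with probability $\omega(y)/N(x)$. It is stopped when it jumps to a site where $Z$ vanishes.

A path $(x_0=o,\dots,x_n)$ has probability $\prod_{k<n}\omega_k(x_{k+1})/N_k(x_k)$. The backward chain started from its final state retraces it with probability $\prod_{k<n}\omega_k(x_k)/N_{k+1}(x_{k+1})$. The ratio telescopes, and depends only on the final state $(x,Z)$:
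\begin{equation}\label{reversal}
\frac{\text{forward probability}}{\text{backward probability}}=\mu(x,Z):=\frac{\omega(x)N(x)}{N_0(o)\prod_y\omega(y)}.
\end{equation}
In particular, the walk reaches $(x,Z)$ with probability at most $\mu(x,Z)$.

The \emph{box} of a state with range $R$ is $\prod_{y\in R}[W(Z(y)),W(Z(y)+1))\subset\R^R$. Distinct configurations with range $R$ have disjoint boxes. If $\nu\le j$, then by \eqref{omegaN},
\begin{equation}\label{mubox}
\mu(x,Z)\le Ce^{2j}\Leb(\text{box}).
\end{equation}
There are at most $e^{Cj}$ connected sets $R\ni o$ with $|R|\le j$. For each of them, at most $e^{2Cj}$ vectors $k\in\N^R$ satisfy $\sum\log(2+k_y)\le Cj$, because $\sum_{i\ge0}(2+i)^{-2}<1$. Hence the boxes of the states with $\nu\le j$ are covered by $e^{Cj}$ unit cubes, and
\begin{equation}\label{mass}
\sum_{(x,Z):\,\nu\le j}\mu(x,Z)\le e^{Cj}.
\end{equation}

\subsection{The orbit of a path}
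Give step $k$ the duration $\lambda_k:=1/(\omega_k(X_k)N_k(X_k))$. Fix $n$ and run the path backwards in a continuous time $s$: it spends time $\lambda_n$ at $X_n$, then time $\lambda_{n-1}$ at $X_{n-1}$, and so on. During the interval of step $k$, set $\omega^s:=\omega_k$. This is non-increasing in $s$, and we take it left-continuous. Let $L_x(s)$ be the time spent at $x$ up to time $s$.

For $t>0$, put $f_x(t):=w(i)$ if $L_x$ reaches $t$ during the interval of the $i$-th visit of $X$ to $x$, and $f_x(t):=0$ if $L_x$ never reaches $t$. The function $f_x$ is non-increasing. Define
$$v^{(n)}_x(\tau):=e^{-\tau}f_x(\ell(\tau)).$$
Thus each site is read on its own clock. The discrepancy between the clocks of $x\in R_n$ and of a neighbour $y$ is measured by
$$\zeta_n(x,y):=\sup_s\Big|\int_0^s\omega(x)^{1/3}\omega(y)\,d(L_x-L_y)\Big|.$$

\begin{lem}\label{pathorbit}
There are constants $K$ and $C$ such that, for every $u$ in the box of $(X_n,Z_n)$, the map $v^{(n)}$ is an orbit on the graph induced on $R_n$, with endpoint $u$ and defect
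$$\xi_x^{(n)}:=C\Big(1+\sum_{y\sim x}\zeta_n(x,y)\Big).$$
Moreover $v_x^{(n)}(\tau)\le e^{-\tau}\omega_n(x)$ and $T_x(\tau)\le CW(Z_n(x))$.
\end{lem}

\begin{proof}
We have $T_x(\tau)=\int_0^{\ell(\tau)}f_x\le\Theta_{n+1}(x)$, so the last assertions follow from the definition and \eqref{omegaN}. If $f_x(t)=w(i)$, then \eqref{omegaN}, regular variation and Lemma \ref{weights}(a) give
$$t\le C\sum_{l\ge i}w(l)^{-2}\le C\ell(\log w(i)).$$
By \eqref{basic}, $v^{(n)}$ is therefore bounded by a constant $K$.

Suppose that $L_x$ first reaches $t$ at time $s$, during the $i$-th visit to $x$. For $y\sim x$, put $\delta:=2\zeta_n(x,y)w(i)^{-1/3}$. The weights being monotone, the second mean value theorem gives, for all $s'\le s$,
$$\Big|\int_0^{s'}\omega(y)\,dL_x-\int_0^{L_y(s')}f_y\Big|\le\delta,\qquad|L_x(s')-L_y(s')|\le\frac\delta{\omega^{s'}(y)}.$$
If $L_y(s)\le t$, take $s'=s$ and note that $\int_{L_y(s)}^tf_y\le\omega^s(y)(t-L_y(s))\le\delta$. Otherwise, take $s'<s$ with $L_y(s')=t$ and note that $\int_{s'}^s\omega(y)\,dL_x\le\omega^{s'}(y)(t-L_x(s'))\le\delta$. In both cases,
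$$\Big|\int_0^s\omega(y)\,dL_x-\int_0^tf_y\Big|\le2\delta.$$
We sum over $y\sim x$. The $l$-th visit to $x$ contributes $1/w(l)$ to $\int N(x)\,dL_x$, so $\int_0^sN(x)\,dL_x$ differs from $u_x-W(i)$ by at most $1/w(i)$. Hence the non-increasing function $\bar h(t):=u_x-\sum_{y\sim x}\int_0^tf_y$ satisfies
\begin{equation}\label{hW}
|\bar h(t)-W(i)|\le\Big(1+4\sum_{y\sim x}\zeta_n(x,y)\Big)w(i)^{-1/3}.
\end{equation}
As $h_x(\tau)=\bar h(\ell(\tau))$, this and Lemma \ref{weights}(a) give the second line of \eqref{orbit}.

For the first line, suppose that $f_x(t)\le e^\sigma$ and let $i$ be the least integer with $w(i)>e^\sigma$. Then $W(i)\le U(\sigma)+Ce^{-\sigma}$. If $i>Z_n(x)$, we have $\bar h(t)\le u_x\le W(i)$. If $i\le Z_n(x)$, the $i$-th visit corresponds to a clock value $t'<t$, and we apply \eqref{hW} to $\bar h(t')\ge\bar h(t)$.
\end{proof}

\subsection{Forward and backward martingales}

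\begin{lem}\label{defect}
For all $s\ge0$, we have $\pp\{\exists n:|\xi^{(n)}|_1\ge C(\nu_n+s)\}\le e^{-s}$. In particular, almost surely, $|\xi^{(n)}|_1\le2C\nu_n$ for all large $n$.
\end{lem}

\begin{proof}
Let $p_k(z):=\omega_k(z)/N_k(X_k)$. For an oriented edge $e=(x,y)$, define
\begin{align*}
M_i(e)&:=\sum_{k<i}\omega_k(x)^{-2/3}1_{\{X_k=x\}}\big(1_{\{X_{k+1}=y\}}-p_k(y)\big),\\
\hat M_i(e)&:=\sum_{i<k\le n}\omega_k(x)^{-2/3}1_{\{X_k=y\}}\big(1_{\{X_{k-1}=x\}}-p_k(x)\big).
\end{align*}
The first is a martingale for the walk, similar to those of Tarr\`es \cite{T}. The second, with $i$ decreasing from $n$, is a martingale for the backward chain. A jump from $x$ to $y$ leaves $\omega(x)$ unchanged, so the jump terms cancel in $\hat M_i-(M_n-M_i)$. What remains is the integral defining $\zeta_n$, taken over the steps $i,\dots,n$, up to two terms of size at most $1$. Thus
$$\zeta_n(e)\le2+2\sup_i|M_i(e)|+\sup_i|\hat M_i(e)|.$$

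Fix a finite set $R$ and let $e$ run over the oriented edges starting in $R$. We claim that
\begin{equation}\label{chernoff}
\pp\Big\{\sum_e\sup_i|M_i(e)|\ge z\Big\}\le C^{|R|}e^{-z/4}.
\end{equation}
Fix signs $s_e$ and integers $l_e\ge0$, and let $\sigma_e$ be the first time when $s_eM(e)\ge l_e$. Put $g_k(y):=\frac12s_e\omega_k(X_k)^{-2/3}$ if $X_k\in R$, $e=(X_k,y)$ and $k<\sigma_e$. Put $g_k(y):=0$ otherwise. The process
$$\prod_{k<i}\big(1+g_k(X_{k+1})\big)\exp\Big(-\sum_{y\sim X_k}p_k(y)g_k(y)\Big)$$
is a positive supermartingale. Since $\sum_kg_k(X_{k+1})^2\le|R|\sum_lw(l)^{-4/3}\le C|R|$, it is at least $\exp(\frac12\sum_es_eM_{i\wedge\sigma_e}(e)-C|R|)$. So all the $\sigma_e$ are finite with probability at most $C^{|R|}\exp(-\frac12\sum l_e)$. Summing over the signs and over the $(l_e)$ with $\sum l_e\ge z-D|R|$ gives \eqref{chernoff}. The same proof applies to $\hat M$ under the backward chain started from any state.

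Now consider the event that, for some $n$, $\lceil\nu_n\rceil=j$ and $|\xi^{(n)}|_1\ge C_1(j+s)$. We bound the forward part by summing \eqref{chernoff} over the possible ranges. We bound the backward part by summing over the final states, using \eqref{reversal} and \eqref{mass}. If $C_1$ is large, the event has probability at most $e^{Cj-cC_1(j+s)}\le e^{-j-s}$. It remains to sum over $j$.
\end{proof}

\begin{lem}\label{activity}
There are $\tau_*$ and $C$ such that, almost surely, for all large $n$,
$$\int_\tau^{2\tau}|v^{(n)}(s)|_1\,ds\le C(\nu_n+\log\tau)\qquad\text{for all }\tau\ge\tau_*.$$
\end{lem}

\begin{proof}
Fix an integer $j$ and a large integer $\tau$. Consider the paths such that
$$\lceil\nu_n\rceil=j,\qquad|\xi^{(n)}|_1\le|R_n|e^{\tau/24},\qquad\int_\tau^{(1+\kappa)\tau}|v^{(n)}|_1\ge C_1(j+\log\tau).$$
There are at most $e^{Cj}$ choices for $R_n$, $X_n$, a lattice cube $Q$ meeting the box, and the lattice cube $Q'$ containing $T(\tau)$. For each choice, Proposition \ref{volume} applies to the union of the boxes, intersected with $Q$. By \eqref{mubox}, the walk follows one of these paths with probability at most $e^{Cj-cC_1(j+\log\tau)}$. This is at most $e^{-j}\tau^{-2}$ if $C_1$ is large. By the Borel--Cantelli lemma, almost surely this happens for no $\tau$ once $n$ is large.

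If instead $|\xi^{(n)}|_1>|R_n|e^{\tau/24}$, the integral is at most $K\tau|R_n|\le C\nu_n$, by Lemma \ref{defect}. We conclude by covering $[\tau,2\tau]$ with a bounded number of such intervals.
\end{proof}

\subsection{Infinite paths}
The next lemma is deterministic. It glues the orbits $v^{(n)}$ into one pseudo-solution.

\begin{lem}\label{glue}
Let $\alpha>0$ and $n_j:=\lceil e^{6j/\alpha}\rceil$. Let $j_0$ be a large integer, depending on $\alpha$. Assume that an infinite path satisfies, for all $n\ge n_{j_0}$ and $j\ge j_0$,
\begin{equation}\label{tame}
N_n(X_n)\ge n^\alpha,\qquad|R_{n_j}|\le j^{3/2},\qquad|\xi^{(n_j)}|_1\le e^{j/100}.
\end{equation}
Then there is a pseudo-solution $\bar v$ on $[j_0,\infty)$ such that, for every integer $j\ge j_0$, the support of $\bar v(j)$ is $R_{n_j}$ and, for every set $F$ disjoint from $R_{n_j}$,
\begin{equation}\label{Theta}
\sum_{x\in F}\Theta_\infty(x)\le\int_j^\infty b(\tau)\Big(e^{-\tau/20}+\sum_{x\in F}\bar v_x(\tau)\Big)d\tau.
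\end{equation}
\end{lem}

\begin{proof}
The total duration $t_x$ of the visits to $x$ after time $n_j$ satisfies
$$t_x\le\sum_{i\ge1}\frac1{w(i)\max(n_j,i-1)^\alpha}\le Cn_j^{-\alpha/2}\le e^{-2j}.$$
So $f_x$ and $v^{(n)}$ also make sense for $n=\infty$, and passing from $n_j$ to $\infty$ shifts the argument of $f_x$ by $t_x$. For $|\tau-j|\le1$, this gives $v_x^{(\infty)}(\tau)=e^{\tau_x-\tau}v_x^{(n_j)}(\tau_x)$ with $0\le\tau_x-\tau\le e^{-j/2}$.

Let $\tilde v^j$ be the smoothed orbit of $v^{(n_j)}$, for the endpoint $W(Z_{n_j})$, extended by $0$ outside $R_{n_j}$. Near time $j$ its coordinates have bounded derivatives, by \eqref{smooth}. Thus Lemma \ref{elem}(a) yields
$$|v^{(n_j)}-\tilde v^j|_1+|v^{(\infty)}-\tilde v^j|_1\le e^{-j/15}\qquad\text{on }[j-1,j+1].$$
Set $\bar v:=(j+1-\tau)\tilde v^j+(\tau-j)\tilde v^{j+1}$ on $[j,j+1]$. The function $a_\tau$ has Lipschitz constant $e^{o(\tau)}$ on $[0,2K]$. So \eqref{smooth} shows that $\bar v$ is a pseudo-solution, and $|\bar v-v^{(\infty)}|_1\le e^{-\tau/20}$. Finally, if $x\notin R_{n_j}$, then $f_x$ vanishes beyond $t_x\le\ell(j)$, so that $\Theta_\infty(x)=\int_0^\infty f_x=\int_j^\infty bv_x^{(\infty)}$.
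\end{proof}

\subsection{Initial configurations}
As in \cite{BSS}, one can start the walk from an initial local time configuration $z_0$, by adding $z_0(y)\in\N$ to each $Z_n(y)$.

\begin{lem}\label{equiv}
On a finite graph, with a given starting point, the laws of the VRRW for any two initial configurations have the same null sets.
\end{lem}

\begin{proof}
We use Rubin's construction \cite{Dav}. Give each vertex $y$ a sequence of independent exponential alarms, with rates $w(Z_0(y)+i)$, $i\ge0$. The current alarm of $y$ runs only while the walk is at a neighbour of $y$. When it rings, the walk jumps to $y$ and the next alarm of $y$ takes over. The jump chain is the VRRW, and it is a function of the alarms which does not involve $z_0$. Changing $z_0$ multiplies the $i$-th rate by $1+O(1/i)$. The Hellinger distances are square summable, so the two product laws are equivalent by Kakutani's theorem \cite{K}.
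\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

The theorem is the union of Propositions \ref{noloc}, \ref{trap} and \ref{as}. The first one does not use orbits.

\begin{prop}\label{noloc}
If $\beta(w)=1$, the range is almost surely infinite.
\end{prop}

\begin{proof}
The increments of $W(Z_n(y))$ lie in $[0,1]$, and its compensator is $\sum_{x\sim y}\Theta_n(x)$. By L\'evy's extension of the Borel--Cantelli lemma (see \cite{HH}), the ratio of these two sequences tends almost surely to $1$ when the compensator diverges.

Suppose that the range is finite. Then some vertex has a local time of order $n$ along a sequence of times. Call $x$ \emph{heavy} if $\log(n/Z_n(x))\le(\log n)^{o(1)}$ along this sequence. If $x$ is heavy, then by Lemma \ref{betaone},
$$\Theta_n(x)\ge\frac{Z_n(x)-1}{Dw(n)}\ge W(n)\exp\big(-(\log n)^{o(1)}\big)\longrightarrow\infty.$$
The same lower bound then holds for $W(Z_n(y))$, for every $y\sim x$. By Lemma \ref{betaone} again, $y$ is heavy. So all vertices are heavy, which contradicts the finiteness of the range.
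\end{proof}

\begin{prop}\label{trap}
Assume that $\beta(w)<1$. There is $r_0$ such that, for every $L$, there is $p(L)>0$ with the following property. If the initial local times are at most $L$ within distance $r_0$ of the starting point, then with probability at least $p(L)$ the walk never reaches distance $r_0$.
\end{prop}

\begin{proof}
Let $r$ be given by Proposition \ref{confine} with $B=4K$, and let $r_0:=\lceil r\rceil+2$. We may replace $G$ by the ball $H$ of radius $r_0$ around the starting point $o$. There are finitely many such balls and configurations. By Lemma \ref{equiv}, it is thus enough to prove that the probability is positive for a given $H$ and the zero configuration.

Let $\alpha:=4^{-|H|}/2$ and $M:=n_{j_0}$, in the notation of Lemma \ref{glue}. We will let $j_0\to\infty$. Let $\kE$ be the event that the first $M$ steps go back and forth on a given edge at $o$. Then $\pp\{\kE\}\ge e^{-2DW(M)}$. We check that, given $\kE$, \eqref{tame} holds with probability tending to $1$.

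The bound on the range is trivial. Next, $\nu_{n_j}=O(j)$, while $W(M)$ tends to infinity and is $e^{o(j_0)}$. So the bound on the defect follows from Lemma \ref{defect} with $s=3DW(M)$.

For the remaining bound, call step $k$ a \emph{drop} if $N_{k+1}(X_{k+1})<N_k(X_k)^{1/4}$. If a jump from $x$ to $y$ is a drop, then $\omega_k(x)$ and $\omega_k(y)$ are at most $CN_k(x)^{1/4}$, by \eqref{omegaN}. So a drop has conditional probability at most $CN_k(X_k)^{-1/4}\omega_k(X_k)^{-2}$. Moreover $\sum_k\omega_k(X_k)^{-2}\le C|H|$. Hence, with probability tending to $1$, no step $k\ge M$ with $N_k(X_k)\ge M^\alpha$ is a drop.

Assume this, let $n\ge M$, and let $k\in[M,n]$ maximize $N_k(X_k)$. We have $N_k(X_k)\ge\sqrt n$. Indeed, if $n\le2M$, this already holds at time $M$. Otherwise some site is visited $n/(2|H|)$ times during $[M,n]$, and we use \eqref{omegaN}. Now list the sites in the order of their first visit from time $k$ on. Since $N_\cdot(x)$ is non-decreasing, induction shows that the $i$-th site has $N\ge N_k(X_k)^{4^{-i}}$ from that visit on. Thus $N_n(X_n)\ge n^\alpha$, and \eqref{tame} holds.

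The pseudo-solution given by Lemma \ref{glue} is supported at time $j_0$ by one edge, so $|\bar v(j_0)|_1\le4K$. By Proposition \ref{confine} and \eqref{Theta}, the sum of $\Theta_\infty(x)$ over the sites at distance $r_0-1$ from $o$ is at most $e^{-cj_0}$. From such a site $x$, the walk jumps to an unvisited vertex with conditional probability at most $D/N_k(x)$. Therefore, given $\kE$, the probability that \eqref{tame} holds and that the walk reaches distance $r_0$ is at most $De^{-cj_0}$. It remains to take $j_0$ large.
\end{proof}

We turn to almost sure localization. In the next two lemmas, the constants are deterministic. We write $\sigma_x:=\log\omega_n(x)$ and $\sigma^*:=\max_x\sigma_x$, and we use the orbit $v=v^{(n)}$ with endpoint $u=W(Z_n)$.

\begin{lem}\label{top}
Assume that $\beta(w)<1$. Almost surely, $\sigma^*+\log n\le C\nu_n$ for all large $n$.
\end{lem}

\begin{proof}
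Since $n\le|R_n|\max Z_n$, it is enough to bound $\sigma^*$. By Lemma \ref{defect}, we may assume that $\sigma^*$ is large and that $|\xi|_1\le e^{\sigma^*/100}$.

Let $l\ge2$ be a constant, and suppose that $|v(s)|_\infty\le e^{-l}$ for some $s\in[\sigma^*/4,\sigma^*/2]$. With $\sigma:=s-l$, \eqref{orbit} gives $\max h(s)\le U(\sigma+1)$, whereas $\max u>U(\sigma+2)$. Until $\max h$ reaches $U(\sigma+2)$, \eqref{orbit} gives $v_x(\tau)\le e^{\sigma+3-\tau}$ for all $x$. As $\dot h=bAv$, we obtain
$$e^{-l/10}b(s)\le U(\sigma+2)-U(\sigma+1)\le De^{\sigma+3}\ell(s)\le Ce^{-l}b(s).$$
This is false if $l$ is large. Hence $|v|_1\ge c$ on $[\sigma^*/4,\sigma^*/2]$, and Lemma \ref{activity} gives $\sigma^*\le C(\nu_n+\log\sigma^*)$.
\end{proof}

\begin{lem}\label{sparse}
Assume that $\beta(w)<\beta<1/2$. Almost surely, for all large $n$,
\begin{gather}
m(\tau):=|\{x:\sigma_x\ge\tau\}|\le C\nu_n\tau^{-\theta}\qquad\text{for all }\tau\ge1,\label{weak}\\
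\nu_n\le C\big(|R_n|+\log N_n(X_n)\big).\label{nu}
\end{gather}
\end{lem}

\begin{proof}
Choose $\Lambda$ with $\Lambda^\theta=2(D+1)$. Let $\tau\le\sigma^*$ be large. Call $y$ \emph{bad} if $\sigma_y\ge\Lambda\tau$ or $\xi_y\ge e^{\tau/100}$. Consider a site $x$ with $\sigma_x\ge\tau$, which is neither bad nor adjacent to a bad site. By \eqref{orbit}, $h_x(\tau/2)\le U(\tau/2+C)$, while $u_x\ge U(\tau-1)$. So
$$\int_{\tau/2}^\infty b\,(Av)_x\ge e^{-C\tau^\beta}.$$
The neighbours of $x$ satisfy $v_y(s)\le e^{\Lambda\tau-s}$, so the part of the integral beyond $2\Lambda\tau$ is exponentially small. Hence there are $y\sim x$ and $s\in[\tau/2,2\Lambda\tau]$ with $v_y(s)\ge e^{-C\tau^\beta}$.

Let $\Delta:=\tau^\theta$. As $\tau^\beta=o(\Delta)$, \eqref{orbit} gives
$$h_y(s)\ge U(s-\Delta/3),\qquad h_y(s-\Delta)\le U(s-2\Delta/3).$$
On $[s-\Delta,s]$, the function $b$ varies by a bounded factor. Therefore $\int_{s-\Delta}^s(Av)_y\ge c\Delta$, and so $\int_{\tau/4}^{2\Lambda\tau}(A^2v)_x\ge c\tau^\theta$. By Lemmas \ref{activity} and \ref{top}, the number of such sites $x$ is at most $C\nu_n\tau^{-\theta}$. Counting the bad sites with Lemma \ref{defect}, we get
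$$\tau^\theta m(\tau)\le C\nu_n+\tfrac12(\Lambda\tau)^\theta m(\Lambda\tau).$$
This also holds for bounded $\tau\ge1$, since $|R_n|\le\nu_n$, and for $\tau>\sigma^*$. Taking the supremum over $\tau$, which is finite, proves \eqref{weak}.

By Lemma \ref{weights}, $\log(2+W(Z_n(x)))\le C(1+\sigma_x^\beta)$. Since $\beta<\theta$, \eqref{weak} gives, for any $L\ge1$,
$$\nu_n\le CL^\beta|R_n|+CL^{\beta-\theta}\nu_n+\log N_n(X_n).$$
Choosing $L$ large proves \eqref{nu}.
\end{proof}

\begin{prop}\label{as}
If $\beta(w)<1/2$, the range is almost surely finite.
\end{prop}

\begin{proof}
Fix $\beta\in(\beta(w),1/2)$ and a large $L$. We work on the event that the range is infinite. By L\'evy's zero--one law, the conditional probability of localization given $\kF_n$ then tends to $0$. By Proposition \ref{trap}, for all large $n$, some site within distance $r_0$ of $X_n$ has $\log\omega_n\ge L$. So there is a finite random $m_0$ such that, for large $n$,
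$$|R_n|\le m_0+C\,m(L)\le m_0+CL^{-\theta}\big(|R_n|+\log N_n(X_n)\big),$$
by Lemma \ref{sparse}. The constants do not depend on $L$, so we may choose $L$ such that $|R_n|\le2m_0+\log N_n(X_n)$. Lemma \ref{top} and \eqref{nu} now give
$$c\log n\le\nu_n\le C\big(m_0+\log N_n(X_n)\big).$$
Thus $N_n(X_n)\ge n^\alpha$ for some $\alpha>0$ and all large $n$. Also $\nu_n=O(\log n)$, so $|R_n|$ and $|\xi^{(n)}|_1$ are $O(\log n)$. Hence \eqref{tame} holds for a large random $j_0$.

The pseudo-solution $\bar v$ of Lemma \ref{glue} is bounded in $\ell^1$ by some random $B$. We apply Proposition \ref{confine} from an integer time $j\ge\max(j_0,\tau_1(B))$. By \eqref{Theta}, there is a finite set $F$ with $\sum_{x\notin F}\Theta_\infty(x)<\infty$.

There are countably many finite sets $F$. For each of them, on the event that this sum is finite, the conditional Borel--Cantelli lemma shows that the walk jumps only finitely often from outside $F$ to an unvisited vertex. It jumps at most $D|F|$ times from $F$ to such a vertex. So the range is finite, and the event we started from has probability $0$.
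\end{proof}

The assumption $\beta(w)<1/2$ was used only in Lemma \ref{sparse}. There, a site of weight $e^\tau$ costs up to $\tau^\beta$ in $\nu_n$, and it is only known to contribute $\tau^{1-\beta}$ to the exponent in Proposition \ref{volume}.

\section{Appendix}

We use the following standard facts, see \cite{R}. A Hardy field can be enlarged to contain the real constants and to be closed under integration, $\exp$, and $\log$ of positive elements. Each element is eventually monotone and has a limit in $[-\infty,\infty]$, so l'H\^opital's rule can be used in both directions. If an element $\sigma$ tends to $+\infty$, the germs $g\circ\sigma^{-1}$ form a Hardy field too, by the chain rule.

We still write $w$ for the Hardy function which extends the weight. Let $\tilde W$ be a primitive of $1/w$. By monotonicity, $W(n)=\tilde W(n)+O(1)$. If $w\to\infty$, we choose the primitive so that the error is $O(1/w(n))$. Put $F(s):=\log\tilde W(e^s)$, which tends to infinity. We have $W(n)\ge n/w(n)$, and $W(n)\le C(\log n)e^{(\log n)^\beta}$ for every $\beta>\beta(w)$. It follows that
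\begin{equation}\label{F}
\lim_{s\to\infty}\frac{\log F(s)}{\log s}=\lim_{s\to\infty}\frac{sF'(s)}{F(s)}=\beta(w),\qquad F'(\log x)=\frac x{w(x)\tilde W(x)}.
\end{equation}

\begin{lem}\label{betaone}
If $\beta(w)=1$, then $\log W(n)=(\log n)^{1+o(1)}$. Moreover, for every $\delta>0$ and all large $k\le n$,
$$\frac n{w(n)}\ge\frac{W(n)}{(\log n)^\delta},\qquad\log\frac nk\le(\log n)^\delta\Big(1+\log\frac{W(n)}{W(k)}\Big).$$
\end{lem}

\begin{proof}
By \eqref{F}, $F(s)=s^{1+o(1)}$ and $F'(s)\ge2s^{-\delta}$ for large $s$. This gives the first two claims, and the third follows by integration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weights}]
By \eqref{F}, $F(s)=o(s^\beta)$ and $F'(s)=o(s^{-\theta})$. As $F'$ is not integrable, $F'\ge s^{-2}$ eventually. So $\log F'=O(\log s)$, and $F''/F'=O(1/s)$. The function
$$\sigma(s):=\log w(e^s)=s-F(s)-\log F'(s)$$
therefore satisfies $\sigma'\to1$. This gives the assertions on $w$ and $W$.

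Define $U$ near $+\infty$ by $U(\sigma(s))=\tilde W(e^s)$. It belongs to a Hardy field, and $b(\log w(x))=1/w'(x)\sim x/w(x)$. This gives (a). Eventually $b\le U\le e^{\tau^\beta}$, and $b\ge\tau^{-2}$ because $b$ is not integrable. Hence $|\log b|\le\tau^\beta$ and $\eps=O(\tau^{-\theta})$.

Any two elements of a Hardy field are eventually comparable. This gives (d), and shows that $\beps$ lies in the field. As $\tau^{-3/2}\le\beps\le C\tau^{-\theta}$, the quotient $\tau\beps'/\beps$ has a limit in $[-3/2,-\theta]$. So $\beps$ is regularly varying with negative index, and l'H\^opital's rule gives successively $\eps'=O(\beps/\tau)$ and $\eps''=O(\beps/\tau^2)$. Finally, we extend $U$ to $\R$ by cutting $\eps$ off smoothly to the left of a large value. This gives (b).
\end{proof}

\begin{lem}\label{loj}
For every $B$ there are a finite set $\kC\subset\R$ and a constant $C$, depending only on $B$ and $D$, such that every $v\ge0$ with $|v|_1\le B$ satisfies
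$$\dist(E_0(v),\kC)\le C\kD_0(v)^{2/3},$$
where $E_0(v)=\sum_xv_x-\frac12\langle v,Av\rangle$ and $\kD_0(v)=\sum_xv_x(1-(Av)_x)^2$.
\end{lem}

\begin{proof}
Consider the finitely many graphs $I$ with at most $2DB$ vertices for which $A_Iv^*=1$ has a real solution. For such a solution, $E_0(v^*)=\frac12\sum v^*_x$. This does not depend on the solution, since $A_I$ is symmetric. Let $\kC$ consist of these values and of $0$.

Let $\eta:=\kD_0(v)^{1/3}$. As $E_0$ is bounded, we may assume that $\eta$ is small. Put $g:=1-Av$ and $I:=\{x:v_x>\eta,\ (Av)_x\ge1/2\}$. At most $2DB$ sites have $(Av)_x\ge1/2$, and the others carry a mass at most $4\eta^3$. Hence $\sum_{x\notin I}v_x\le C\eta$. Also $|g_x|\le\eta$ on $I$. So the vector $1\in\R^I$ is within $C\eta$ of $A_Iv|_I$.

There are finitely many possible matrices $A_I$, and $\eta$ is small. So $1$ belongs to the range of $A_I$, and there is a solution $v^*\in\R^I$ with $|v^*-v|_1\le C\eta$. Now
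$$E_0(v^*)-E_0(v)=\langle g,v^*-v\rangle+O(\eta^2).$$
The sites of $I$ contribute $O(\eta^2)$ to the scalar product. By the Cauchy--Schwarz inequality, the others contribute at most $(\kD_0(v)\sum_{x\notin I}v_x)^{1/2}\le C\eta^2$.
\end{proof}

\end{document}
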